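# Sharp dimension-free stability of the entropy power inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the deficit in the Shannon–Stam entropy power inequality controls the squared Hellinger distance of the summands from Gaussians with a common covariance. Only finiteness of the entropies is assumed. The constant is absolute, and the exponent and the dependence on the weights are optimal. One step of the proof resembles the splitting argument used by Böröczky, Kalantzopoulos and Xi for the equality case of Barthe's inequality.

## 1. Introduction

A random vector $X$ in $\mathbb R^n$ has *finite entropy* if it has a density $p$ with $p\log p\in L^1$. Then $h(X)=-\int p\log p$. Let $Y_1,\dots,Y_k$, $k\ge2$, be independent with finite entropies, and let $\lambda_i>0$ with $\sum_i\lambda_i=1$. Put
$$
Z=\sum_i\sqrt{\lambda_i}\,Y_i,\qquad \delta=h(Z)-\sum_i\lambda_i h(Y_i).
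$$
By Jensen's inequality, $h(Z)$ is well defined in $(-\infty,\infty]$. The entropy power inequality (EPI) of Shannon and Stam says that $\delta\ge0$; see [10]. Equality holds for Gaussians with a common covariance.

The stability problem asks whether a small deficit forces the $Y_i$ to be close to such Gaussians, and at what rate. It is stated explicitly in [15, §1.2].

### Previous results

- Carlen and Soffer [7] proved qualitative stability under uniform bounds on the Fisher information and the second-moment tails.
- Quantitative bounds are known under structural hypotheses. Ball, Barthe and Naor [3] and Johnson and Barron [19] assume a spectral gap. Ball and Nguyen [4], Courtade, Fathi and Pananjady [9], and Eldan and Mikulincer [14] assume log-concavity or uniform log-concavity.
- Without such hypotheses, stability fails in relative entropy and in the Wasserstein distance $W_2$ [9].
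- Gavalakis and Kontoyiannis [15] proved qualitative stability in the Lévy metric on $\mathbb R$ under a moment condition.
- The best general result known to us is due to El Fartass, Gavalakis and Kontoyiannis [12]. In fixed dimension, for $k=2$ and equal weights, $\delta\to0$ implies that the $L^1$ distance to the extremizers tends to zero. Their theorem gives no rate.

For related inequalities, Ammari [1] proved sharp Hellinger stability of extremizable Brascamp–Lieb inequalities. His constant depends on the datum, so the estimate does not directly pass to the degenerate limit of Young's inequality that yields the EPI. Dimension-free stability of the Gaussian logarithmic Sobolev inequality is due to Dolbeault, Esteban, Figalli, Frank and Loss [11].

### New results

For densities $p,g$, write
$$
d_H^2(p,g)=1-\int\sqrt{pg},\qquad d_{TV}(p,g)=\tfrac12\|p-g\|_1,
$$
so that $d_{TV}^2\le2d_H^2$. We use the same notation for random vectors and their laws. Set
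$$
\omega_i=\lambda_i(1-\lambda_i),\qquad s=\sum_i\omega_i .
$$

**Theorem 1.** *For all $n$, $k$, $(\lambda_i)$ and all independent $Y_i$ with finite entropies,*
$$
\boxed{\ \delta\ \ge\ \frac1{2000}\ \inf_{K\succ0,\ m_1,\dots,m_k\in\mathbb R^n}\ \sum_{i=1}^k\lambda_i(1-\lambda_i)\,d_H^2\big(Y_i,\mathcal N(m_i,K)\big).\ }
$$

Section 7 shows that the exponent $2$ and the order of each weight $\lambda_i(1-\lambda_i)$ are optimal, even if $d_H$ is replaced by $d_{TV}$. We have not optimized the constant.

There is also a purely entropic statement. Let $G$ be a standard Gaussian vector independent of $X$, and define
$$
\mathcal D(X,K)=h\Big(\frac{X+K^{1/2}G}{\sqrt2}\Big)-\frac12h(X)-\frac12h(K^{1/2}G)\ \ge 0 .
$$

**Theorem 2.** *If $\delta<s/2000$, there is $K\succ0$ such that $\sum_i\omega_i\,\mathcal D(Y_i,K)\le22\,\delta$.*

This is a dimension-free Euclidean counterpart, for small deficit, of the entropic Freiman–Ruzsa inequality of Gowers, Green, Manners and Tao [16]. A qualitative statement of this type in fixed dimension appears in [12].

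**Corollary 3.** *Let $X,Y$ be independent with finite entropies, in any dimension.*

*(a) If $X$ and $Y$ have the same law, then*
$$
\inf_{m,K}d_{TV}\big(X,\mathcal N(m,K)\big)\le 90\,\Big[h\Big(\frac{X+Y}{\sqrt2}\Big)-h(X)\Big]^{1/2}.
$$

*(b) (Stability of the Kac–Bernstein theorem.) If $h(X\pm Y)<\infty$, then*
$$
\inf_{m,m',K}\Big[d_H^2\big(X,\mathcal N(m,K)\big)+d_H^2\big(Y,\mathcal N(m',K)\big)\Big]\le4000\,I(X+Y;X-Y).
$$

Both parts follow from Theorem 1 with $\lambda_1=\lambda_2=\frac12$. For (b), the mutual information equals the sum of the deficits of $(X,Y)$ and $(X,-Y)$.

### Method

Böröczky, Kalantzopoulos and Xi [5] identify the Gaussian part of an extremizer of Barthe's inequality as follows. They regularize by Gaussians and show that a vector field attached to the extremizer splits along several transversal orthogonal decompositions. A Fourier support argument, together with a growth bound, then forces the field to be affine.

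Our first step for near-extremizers of the EPI resembles this argument. The score is analogous to the Brenier map, and Hermite expansions in the regularizing noise to the Fourier transform. This shows that the Hessian of the log-density is nearly constant at every scale (Section 3). A Riccati equation then selects one covariance for all scales (Section 4), and a martingale argument selects the means (Section 5).

Several ingredients have precedents. Hermite analysis of the Fisher information deficit goes back to Brown [6]. Lemma 6 is in the spirit of the variance drop lemma of [2]. Eldan and Mikulincer [14] related the deficit to fluctuations of conditional covariances. Lemma 10 adapts the variance argument of Eldan's stochastic localization [13].

## 2. The heat flow

In Sections 2–5, the vectors $X$ and $Y_i$ are bounded and have finite entropy. Boundedness is removed in Section 6. For matrices, $\|\cdot\|$ denotes the Hilbert–Schmidt norm.

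Let $X_t=X+B_t$, where $B$ is an independent standard Brownian motion, and let $p_t$ be the density of $X_t$. Define
$$
\rho_t=\nabla\log p_t,\qquad H_t=-\nabla\rho_t(X_t),\qquad J_t=\mathbb EH_t,\qquad V(t)=\mathbb E\|H_t-J_t\|^2 .
$$
We use the following standard facts.

**Scores.** Differentiating the Gaussian kernel gives
$$
y+t\rho_t(y)=\mathbb E[X\mid X_t=y],\qquad H_t=t^{-1}I-t^{-2}\operatorname{Cov}(X\mid X_t).
$$
Thus $\rho_t$ has linear growth and $H_t$ is bounded, locally uniformly in $t>0$. Also $\mathbb E\rho_t(X_t)=0$ and $J_t=\operatorname{Cov}(\rho_t(X_t))\succeq0$.

**De Bruijn's identity.** The function $t\mapsto h(X_t)$ is continuous on $[0,\infty)$ and has derivative $\frac12\operatorname{tr}J_t$ for $t>0$. More generally, $K\mapsto h(X+K^{1/2}G)$ is $C^1$ on positive definite matrices, with gradient $\frac12J_1$ at $K=I$.

**Time reversal** [17]. For fixed $T$, the process $\Xi_u=X_{T-u}$, $0\le u<T$, satisfies $d\Xi_u=\rho_{T-u}(\Xi_u)\,du+dW_u$ for a Brownian motion $W$.

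Call a smooth family $f_t(y)$ a *reverse martingale* if $\mathbb E[f_t(X_t)\mid X_T]=f_T(X_T)$ for $t<T$. For such a family, Itô's formula gives
$$
f_t(X_t)-f_T(X_T)=\int_0^{T-t}\nabla f_{T-u}(X_{T-u})\,dW_u. \tag{1}
$$
In the square-integrable case it follows that
$$
\operatorname{Cov}(f_t(X_t)\mid X_T)=\mathbb E\Big[\int_t^T(\nabla f_r\nabla f_r^{\mathsf T})(X_r)\,dr\ \Big|\ X_T\Big]. \tag{2}
$$
Both $\rho_t(y)$ and $y+t\rho_t(y)$ are reverse martingales. Hence so is $y+(t+c)\rho_t(y)$ for every constant $c$.

**Mehler's formula.** Let $\Gamma,\Gamma'$ be jointly Gaussian standard vectors with $\mathbb E[\Gamma\mid\Gamma']=A\Gamma'$. Let $\mathcal H_d$ be the isometry from symmetric $d$-tensors onto the degree-$d$ Hermite subspace of Gaussian $L^2$. Then
$$
\mathbb E[\mathcal H_d(f)(\Gamma)\mid\Gamma']=\mathcal H_d\big((A^{\mathsf T})^{\otimes d}f\big)(\Gamma'). \tag{3}
$$

For a Gaussian of covariance $I$, one has $H_t=I/(1+t)$. We measure the departure from this by
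$$
U_t=H_t-\frac I{1+t},\qquad q(t)=\mathbb E\|U_t\|^2,\qquad P(X)=\int_0^\infty t\,q(t)\,dt .
$$
Applying (2) to $\rho_t$ gives $J_t'=-\mathbb EH_t^2$, or equivalently
$$
\frac d{dt}\big[(1+t)^2\,\mathbb EU_t\big]=-(1+t)^2\,\mathbb EU_t^2. \tag{4}
$$

## 3. Quantitative splitting

An index $i$ or $Z$ on the objects of Section 2 means that $X=Y_i$ or $X=Z$.

**Proposition 4.** *We have*
$$
\sum_i\omega_i\int_0^\infty t\,\mathbb E\|H_{i,t}-J_{Z,t}\|^2\,dt\le42\,\delta .
$$

The main lemma concerns a field that is a function of one variable plus a function of an independent one. If the field is also close to a function of a linear combination of the two variables, then the Hessian is nearly constant.

**Lemma 5.** *Let $X,G,\xi$ be independent, with $G,\xi$ standard Gaussian. Let $t>0$, $0<\kappa\le1$ and $T=(1+\kappa)t$. Realize $X_t=X+\sqrt t\,G$ and $X_T=X_t+\sqrt{\kappa t}\,\xi$. Suppose that*
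$$
\Phi=\rho_t(X_t)+g(\xi)-\zeta(X_T),
$$
*where the terms are square integrable and $\mathbb E[g(\xi)\xi^{\mathsf T}]$ is symmetric negative semidefinite. Then*
$$
\int_t^TV(r)\,dr\le5\,\mathbb E|\Phi|^2 .
$$

*Proof.* Put $\alpha=(1+\kappa)^{-1/2}$ and $\beta=\sqrt\kappa\,\alpha$. Averaging over $X$ gives
$$
\mathbb E[\Phi\mid G,\xi]=f(G)+g(\xi)-z(\alpha G+\beta\xi)
$$
for functions $f,z$ in Gaussian $L^2$. Let $f_d,g_d,z_d$ be the Hermite components of degree $d$.

By (3), the projections of $z_d(\alpha G+\beta\xi)$ onto functions of $G$ and of $\xi$ are $\alpha^dz_d(G)$ and $\beta^dz_d(\xi)$. So for $d\ge1$, the degree-$d$ component of $\mathbb E[\Phi\mid G,\xi]$ has squared norm
$$
\sigma_d=\|f_d-\alpha^dz_d\|_2^2+\|g_d-\beta^dz_d\|_2^2+(1-\alpha^{2d}-\beta^{2d})\|z_d\|_2^2 .
$$
For $d\ge2$ we have $1-\alpha^{2d}-\beta^{2d}\ge2\alpha^2\beta^2\ge2\beta^{2d}$. By Cauchy–Schwarz,
$$
\|g_d\|_2^2\le\big(\|g_d-\beta^dz_d\|_2+\beta^d\|z_d\|_2\big)^2\le\tfrac32\sigma_d .
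$$
Summing over $d\ge2$ and using the hypothesis on the linear part of $g$, we obtain
$$
g(\xi)=c-\Lambda(X_T-X_t)+\tilde g(\xi),\qquad \Lambda\succeq0,\qquad \mathbb E|\tilde g(\xi)|^2\le\tfrac32\mathbb E|\Phi|^2 ,
$$
with $c$ and $\Lambda$ deterministic. Thus $\rho_t(X_t)+\Lambda X_t$ differs from a function of $X_T$ by $\Phi-\tilde g(\xi)$. Consequently,
$$
\mathbb E\operatorname{tr}\operatorname{Cov}\big(\rho_t(X_t)+\Lambda X_t\mid X_T\big)\le\big(1+\sqrt{3/2}\big)^2\,\mathbb E|\Phi|^2\le5\,\mathbb E|\Phi|^2 .
$$

Apply (2) to the reverse martingale $r\mapsto\rho_r(y)+\Lambda\big(y+(r-t)\rho_r(y)\big)$. The left side above equals
$$
\int_t^T\mathbb E\big\|\Lambda-(I+(r-t)\Lambda)H_r\big\|^2\,dr .
$$
Centering the random matrix can only decrease the integrand, which is therefore at least $\mathbb E\|(I+(r-t)\Lambda)(H_r-J_r)\|^2$. This is at least $V(r)$ because $\Lambda\succeq0$. ∎

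To treat all summands at once, write $a_i=\sqrt{\lambda_i}$ and $b_i=\sqrt{1-\lambda_i}$. Let $G_1,\dots,G_k,\eta$ be independent standard Gaussian vectors, independent of $\mathbf Y=(Y_i)_i$. Put $\mathbf G=(G_i)_i$ and
$$
\xi_i=\frac{a_i}{b_i}\sum_{j\ne i}a_jG_j+b_i\eta,\qquad \mathcal F_i=\sigma(Y_i,G_i,\xi_i).
$$
Each $\xi_i$ is standard Gaussian and independent of $(\mathbf Y,G_i)$.

**Lemma 6.** *If $R$ is a centered square-integrable function of $(\mathbf Y,\mathbf G)$, then*
$$
\sum_i\mathbb E\big|\mathbb E[R\mid\mathcal F_i]\big|^2\le2\,\mathbb E|R|^2 .
$$

*Proof.* We may take $R$ scalar. Expand $R=\sum_{d\ge0}\mathcal H_d(f_d(\mathbf Y))(\mathbf G)$.

Let $e_i$ be the standard basis of $\mathbb R^k$ and put $u_i=(a_i/b_i)\sum_{j\ne i}a_je_j$. The covariance matrix of $\mathbb E[\mathbf G\mid G_i,\xi_i]$ is
$$
C_i=(e_ie_i^{\mathsf T}+u_iu_i^{\mathsf T})\otimes I_n .
$$
Since $u_i\perp e_i$ and $|u_i|^2=\lambda_i$, we have $0\preceq C_i\preceq I$ and $\sum_iC_i\preceq2I$. Hence, for $d\ge1$,
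$$
\sum_iC_i^{\otimes d}\preceq\Big(\sum_iC_i\Big)\otimes I^{\otimes(d-1)}\preceq2I .
$$
By (3) and Jensen's inequality,
$$
\mathbb E\big|\mathbb E[R\mid\mathcal F_i]\big|^2\le\mathbb E\big|\mathbb E[f_0\mid Y_i]\big|^2+\sum_{d\ge1}\mathbb E\langle f_d,C_i^{\otimes d}f_d\rangle .
$$
Now sum over $i$. The first terms add up to at most $\mathbb Ef_0^2$, because $f_0$ is centered and centered functions of different $Y_i$ are orthogonal. The remaining terms add up to at most $2\sum_{d\ge1}\mathbb E|f_d|^2$. ∎

*Proof of Proposition 4.* Fix $t>0$. Realize $Y_{i,t}=Y_i+\sqrt t\,G_i$ and $Z_t=\sum_ia_iY_{i,t}$, and put
$$
R=\sum_ia_i\rho_{i,t}(Y_{i,t})-\rho_{Z,t}(Z_t),\qquad \Delta(t)=\mathbb E|R|^2 .
$$
The Stam–Blachman identity $\rho_{Z,t}(Z_t)=\mathbb E[\sum_ia_i\rho_{i,t}(Y_{i,t})\mid Z_t]$ gives
$$
\Delta(t)=\sum_i\lambda_i\operatorname{tr}J_{i,t}-\operatorname{tr}J_{Z,t}.
$$
So the deficit of $(Y_{i,t})_i$ has derivative $-\Delta(t)/2$. It starts at $\delta$ and stays nonnegative by the EPI. Therefore
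$$
\int_0^\infty\Delta(t)\,dt\le2\delta. \tag{5}
$$

Gaussian integration by parts gives $\mathbb E[RG_i^{\mathsf T}]=a_i\sqrt t\,(J_{Z,t}-J_{i,t})$. By Bessel's inequality,
$$
t\sum_i\lambda_i\|J_{i,t}-J_{Z,t}\|^2\le\Delta(t). \tag{6}
$$

Next fix $i$. For $j\ne i$, write $G_j=(a_ia_j/b_i)\xi_i+G_j'$. The family $(Y_j,G_j')_{j\ne i}$ is independent of $\mathcal F_i$. In particular, $Z_t$ is the sum of $a_i(Y_{i,t}+b_i\sqrt t\,\xi_i)$ and a vector independent of $\mathcal F_i$. Hence
$$
a_i^{-1}\,\mathbb E[R\mid\mathcal F_i]=\rho_{i,t}(Y_{i,t})+g(\xi_i)-\zeta(Y_{i,t}+b_i\sqrt t\,\xi_i)
$$
for some function $\zeta$, where $g(\xi_i)=a_i^{-1}\sum_{j\ne i}a_j\mathbb E[\rho_{j,t}(Y_{j,t})\mid\xi_i]$. All three terms are square integrable, and
$$
\mathbb E[g(\xi_i)\xi_i^{\mathsf T}]=-\frac{\sqrt t}{b_i}\sum_{j\ne i}\lambda_jJ_{j,t}\preceq0 .
$$
Lemma 5 with $\kappa=1-\lambda_i$, followed by Lemma 6, yields
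$$
\sum_i\lambda_i\int_t^{(2-\lambda_i)t}V_i(r)\,dr\le10\,\Delta(t).
$$
Integrating in $t$ and using (5), we get
$$
\sum_i\frac{\omega_i}{2-\lambda_i}\int_0^\infty rV_i(r)\,dr\le20\,\delta .
$$
Finally, $\mathbb E\|H_{i,t}-J_{Z,t}\|^2=V_i(t)+\|J_{i,t}-J_{Z,t}\|^2$. The first terms contribute at most $40\delta$ to the sum in the proposition. By (5), (6) and $\omega_i\le\lambda_i$, the second terms contribute at most $2\delta$. ∎

## 4. Choosing the covariance

**Lemma 7.** *If $K\succ0$ has eigenvalues $\kappa_1,\dots,\kappa_n$, then*
$$
\mathcal D(X,K)+\mathcal D(X,I)\ge\frac14\sum_j|\log\kappa_j|-n\log2 .
$$

*Proof.* Let a prime denote projection onto the span of the eigenvectors with $\kappa_j\ge1$, and a double prime the complementary projection. Adding independent noise increases entropy, and conditioning decreases it. Hence
$$
h(X+K^{1/2}G)\ge h(X+K^{1/2}G')\ge h(X'')+h(G')+\tfrac12\sum_j\log_+\kappa_j .
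$$
Likewise $h(X+G)\ge h(X')+h(G'')$. Add these inequalities, use $h(X')+h(X'')\ge h(X)$, and substitute into the definition of $\mathcal D$. ∎

**Proposition 8.** *If $\delta\le s/2000$, there is $K\succ0$ such that*
$$
\sum_i\omega_i\,P(K^{-1/2}Y_i)\le44\,\delta .
$$

*Proof.* Put $w_i=\omega_i/s$. By Lemma 7, the function $\sum_iw_i\mathcal D(Y_i,K)$ attains its minimum at some $K\succ0$. Replace every $Y_i$ by $K^{-1/2}Y_i$. This preserves $\delta$ and moves the minimizer to $I$. Vanishing of the gradient there gives $\sum_iw_iJ_{i,1}=I/2$.

Set
$$
\bar U_t=\sum_iw_i\,\mathbb EU_{i,t},\qquad \bar q(t)=\sum_iw_i\,q_i(t),
$$
so that $\bar U_1=0$. The quantity $\bar q(t)-\|\bar U_t\|^2$ is the variance of $H_{i,t}$ when the index $i$ is also random, with law $(w_i)$. It is therefore at most the mean squared distance from $J_{Z,t}$. Proposition 4, applied in the new position, gives
$$
Q:=\int_0^\infty t\big(\bar q(t)-\|\bar U_t\|^2\big)\,dt\le\frac{42\delta}s\le0.021 .
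$$

Integrate (4) from $1$ to $t$. The Hilbert–Schmidt norm of a positive semidefinite matrix is at most its trace, so
$$
(1+t)^2\|\bar U_t\|\le e(t):=\Big|\int_1^t(1+r)^2\bar q(r)\,dr\Big| .
$$
For $L\ge1$, let $\Pi(L)=\int_{1/L}^Lt\,\bar q(t)\,dt$. If $r$ lies between $1$ and $t$, then $t/(1+t)^2\le r/(1+r)^2$. Hence
$$
\frac{t\,e(t)}{(1+t)^2}\le\Pi(L)\qquad\text{for }1/L\le t\le L .
$$
By Fubini's theorem,
$$
\int_{1/L}^L\frac{e(t)}{(1+t)^2}\,dt\le\int_{1/L}^L(1+r)\min(r,1)\,\bar q(r)\,dr\le2\,\Pi(L).
$$
Together these bounds give $\int_{1/L}^Lt\|\bar U_t\|^2dt\le2\Pi(L)^2$. Thus
$$
\Pi(L)\le Q+2\,\Pi(L)^2 .
$$

The function $\Pi$ is continuous and $\Pi(1)=0$. It cannot take the value $0.022$, because $0.021+2(0.022)^2<0.022$. So $\Pi(L)<0.022$ for all $L$, and therefore
$$
\Pi(L)\le Q/0.956\le44\,\delta/s .
$$
Let $L\to\infty$. ∎

## 5. Choosing the means

**Proposition 9.** *We have*
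$$
\inf_m d_H^2\big(X,\mathcal N(m,I)\big)\le45\,P(X)\qquad\text{and}\qquad\mathcal D(X,I)\le\tfrac12P(X).
$$

Assume that $P=P(X)<\infty$, and define
$$
S_t=X_t+(1+t)\rho_t(X_t).
$$
For $\mathcal N(m,I)$, this process is identically $m$. In general it is a reverse martingale with gradient $-(1+t)U_t$, so (2) gives
$$
\mathbb E|S_t-S_T|^2=\int_t^T(1+r)^2q(r)\,dr\qquad(t<T). \tag{7}
$$
The weight $(1+r)^2$ grows faster than the weight $r$ in $P$, so (7) does not bound the variance of $S_1$. This reflects the possibility of a small mass far away. We prove instead that $S_1$ concentrates in a truncated sense.

**Lemma 10.** *There is $m\in\mathbb R^n$ such that*
$$
\mathbb E\big[1-e^{-\frac38|S_1-m|^2}\big]\le\frac{64}3P .
$$

*Proof.* For $t>1$, let $A_t=\operatorname{Cov}(X_1\mid X_t)$. The reverse martingale $y+(r-1)\rho_r(y)$ equals $y$ at $r=1$. Its gradient at $X_r$ is $\frac2{1+r}I-(r-1)U_r$. By (2),
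$$
\|A_t\|_{\rm op}\le\frac{4(t-1)}{t+1}+2\,\mathbb E\Big[\int_1^t(r-1)^2\|U_r\|^2dr\ \Big|\ X_t\Big]. \tag{8}
$$

Fix $\theta\in\mathbb R^n$ and let $\varphi=e^{\mathrm i\langle\theta,S_1\rangle}$, a function of $X_1$. Put
$$
\varphi_t(y)=\mathbb E[\varphi\mid X_t=y],\qquad v(t)=\mathbb E|\varphi-\varphi_t(X_t)|^2 .
$$
Differentiating the Gaussian kernel gives $\nabla\varphi_t(X_t)=\operatorname{Cov}(\varphi,X_1\mid X_t)/(t-1)$. Cauchy–Schwarz, applied to the real and imaginary parts, yields
$$
|\nabla\varphi_t(X_t)|^2\le\frac{\|A_t\|_{\rm op}\operatorname{Var}(\varphi\mid X_t)}{(t-1)^2}.
$$
By (2), $v$ is locally absolutely continuous on $(1,\infty)$, with $v'(t)=\mathbb E|\nabla\varphi_t(X_t)|^2$. Insert (8), and use $\operatorname{Var}(\varphi\mid X_t)\le1$ on its second term:
$$
v'(t)\le\frac4{t^2-1}\,v(t)+\frac2{(t-1)^2}\int_1^t(r-1)^2q(r)\,dr .
$$

As $t\to\infty$ we have $v(t)\to1-|\mathbb E\varphi|^2$. Indeed, $\varphi$ is bounded and $I(X_1;X_t)\le\mathbb E|X_1|^2/(2(t-1))\to0$, so Pinsker's inequality applies. Since $\int_3^\infty4(t^2-1)^{-1}dt=\log4$, Grönwall's inequality and Fubini's theorem give
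$$
1-|\mathbb E\varphi|^2\le4\Big[v(3)+\int_1^3(r-1)^2q(r)\,dr+2\int_3^\infty(r-1)q(r)\,dr\Big].
$$
Moreover, $v(3)\le\mathbb E\langle\theta,S_1-S_3\rangle^2$, because $e^{\mathrm i\langle\theta,S_3\rangle}$ is a function of $X_3$.

Average over $\theta\sim\mathcal N(0,\frac34I)$ and use (7). With $S_1'$ an independent copy of $S_1$, we obtain
$$
\mathbb E\big[1-e^{-\frac38|S_1-S_1'|^2}\big]\le4\int_1^3\Big[\tfrac34(1+r)^2+(r-1)^2\Big]q(r)\,dr+8\int_3^\infty(r-1)q(r)\,dr .
$$
The bracket is convex and at most $16r/3$ at $r=1$ and $r=3$, hence on all of $[1,3]$. So the right side is at most $64P/3$. Take for $m$ a suitable value of $S_1'$. ∎

*Proof of Proposition 9.* For the first bound we use a standard Hellinger-process argument; compare [18]. Take $m$ from Lemma 10, and set
$$
\mathcal A=\int_0^\infty\frac{|S_r-m|^2}{(1+r)^2}\,dr,\qquad \mathcal B=\int_0^\infty\frac{|S_r-S_1|^2}{(1+r)^2}\,dr .
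$$
Then $\mathcal A\le2|S_1-m|^2+2\mathcal B$. By (7),
$$
\mathbb E\mathcal B=\int_0^\infty(1+r)\min(r,1)\,q(r)\,dr\le2P .
$$
Since $1-e^{-x-y}\le1-e^{-x}+y$ for $x,y\ge0$, it follows that
$$
\mathbb E\big[1-e^{-3\mathcal A/16}\big]\le\Big(\frac{64}3+\frac34\Big)P. \tag{9}
$$

Let $g_t$ be the density of $\mathcal N(m,(1+t)I)$. Both $g_t$ and $p_t$ evolve by the heat semigroup, so $g_t/p_t$ is a positive reverse martingale. Its logarithmic gradient at $X_t$ is $-(S_t-m)/(1+t)$. Write $\ell_t=(g_t/p_t)(X_t)$. For $0<t<T$, formula (1) gives
$$
\ell_t=\ell_T\,e^{M-\langle M\rangle/2}.
$$
Here $M$ is the terminal value of a continuous local martingale starting at zero, and its quadratic variation satisfies $\langle M\rangle\le\mathcal A$.

Exponential local martingales have expectation at most one. Hence Cauchy–Schwarz gives
$$
\mathbb E\big[\ell_T^{1/4}e^{-3\mathcal A/16}\big]\le\mathbb E\Big[\ell_t^{1/4}\big(e^{-M/2-\langle M\rangle/8}\big)^{1/2}\Big]\le\Big(\int\sqrt{p_tg_t}\Big)^{1/2}.
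$$
As $T\to\infty$, we have $\mathbb E|\ell_T-1|=\|g_T-p_T\|_1\to0$, since after rescaling by $\sqrt T$ both densities converge in $L^1$ to the standard Gaussian. As $t\to0$, we have $p_t\to p_0$ and $g_t\to g_0$ in $L^1$. Therefore, by (9),
$$
d_H^2\big(X,\mathcal N(m,I)\big)\le1-\big(\mathbb Ee^{-3\mathcal A/16}\big)^2\le2\Big(\frac{64}3+\frac34\Big)P\le45P .
$$

For the second bound, put $x=t/(1+t)$ and
$$
F(x)=h(X_t)-\frac n2\log\big(2\pi e(1+t)\big).
$$
This function extends continuously to $[0,1]$ with $F(1)=0$, because $h(X_t)$ lies between $h(B_t)$ and the entropy of the Gaussian with the covariance of $X_t$. De Bruijn's identity and (4) give $-F''(x)\,dx=\frac12(1+t)^2q(t)\,dt$. In particular $F$ is concave, and
$$
\begin{aligned}
\mathcal D(X,I)&=F(\tfrac12)-\frac{F(0)+F(1)}2=-\frac12\int_0^1\min(x,1-x)F''(x)\,dx\\
&=\frac14\int_0^\infty(1+t)\min(t,1)\,q(t)\,dt\le\frac P2 .\qquad\blacksquare
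\end{aligned}
$$

## 6. Proofs of Theorems 1 and 2

**Bounded summands.** If $\delta>s/2000$, Theorem 1 is trivial because $d_H^2\le1$. Otherwise, take $K$ from Proposition 8 and apply Proposition 9 to each $K^{-1/2}Y_i$. By affine invariance,
$$
\sum_i\omega_i\inf_m d_H^2\big(Y_i,\mathcal N(m,K)\big)\le45\cdot44\,\delta\le2000\,\delta,\qquad \sum_i\omega_i\mathcal D(Y_i,K)\le22\,\delta .
$$

**Theorem 1 in general.** We may assume $h(Z)<\infty$. Let $Y_i^L$ be independent, with the laws of $Y_i$ conditioned on $|Y_i|\le L$. Define $Z^L$ and $\delta^L$ accordingly. As $L\to\infty$, we have $Y_i^L\to Y_i$ in total variation and $h(Y_i^L)\to h(Y_i)$.

Let $p$ be the density of $Z$. Let $u_L$ be the density of $Z^L$ multiplied by $\prod_i\mathbb P(|Y_i|\le L)$. Then $u_L\uparrow p$ almost everywhere, and
$$
|u_L\log u_L|\le p|\log p|+p .
$$
Dominated convergence gives $h(Z^L)\to h(Z)$, so $\delta^L\to\delta$. By the triangle inequality, $d_H^2(Y_i^L,\gamma)\to d_H^2(Y_i,\gamma)$ uniformly over all Gaussians $\gamma$. Theorem 1 follows.

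**Theorem 2 in general.** We use the following fact from [12, §2]. If $X,Y$ are independent with finite entropies and $h(X+Y)<\infty$, then $h(X+W)<\infty$ for every independent $W$ with finite second moment.

Since $h(Z)<\infty$, this shows that $h(Y_i+K^{1/2}G)$ is finite for every $i$ and every $K\succ0$. The dominated convergence argument above then gives $h(Y_i^L+K^{1/2}G)\to h(Y_i+K^{1/2}G)$.

For large $L$ we have $\delta^L\le s/2000$. So there are $K_L\succ0$ with $\sum_i\omega_i\mathcal D(Y_i^L,K_L)\le22\delta^L$. Both $\mathcal D(Y_1^L,K_L)$ and $\mathcal D(Y_1^L,I)$ remain bounded. By Lemma 7, a subsequence of $K_L$ converges to some $K\succ0$.

For $0<c<1$, eventually $K_L\succeq cK$ along this subsequence. Hence
$$
\liminf_L h(Y_i^L+K_L^{1/2}G)\ge h\big(Y_i+(cK)^{1/2}G\big)\ge h(Y_i+K^{1/2}G)+\frac n2\log c .
$$
The last step is the data-processing inequality $I(Y_i;Y_i+K^{1/2}G)\le I(Y_i;Y_i+(cK)^{1/2}G)$. Letting $c\uparrow1$ gives $\mathcal D(Y_i,K)\le\liminf_L\mathcal D(Y_i^L,K_L)$, which proves Theorem 2. ∎

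## 7. Sharpness

Fix $k$, the weights and an index $i$, and first let $n=1$. Let $\gamma$ be the standard Gaussian measure. Choose a nonzero $\psi\in C_c^\infty(\mathbb R)$ orthogonal to $1,x,x^2$ in $L^2(\gamma)$, with Hermite components $\psi_d$.

For small $\tau>0$, give $Y_i$ the law $(1+\tau\psi)\gamma$, and give all other summands the law $\gamma$. Then $Z$ has law $(1+\tau\sum_d\lambda_i^{d/2}\psi_d)\gamma$, and this sum is a bounded function. All these laws have mean $0$ and variance $1$. Expanding the entropies gives
$$
\delta=\frac{\tau^2}2\sum_{d\ge3}(\lambda_i-\lambda_i^d)\|\psi_d\|_{L^2(\gamma)}^2+O(\tau^3)\le\frac{\tau^2}2\lambda_i(1-\lambda_i)\|\psi'\|_{L^2(\gamma)}^2+O(\tau^3).
$$

Now let $\gamma'$ be a Gaussian with $d_{TV}(Y_i,\gamma')\le d_{TV}(Y_i,\gamma)=O(\tau)$. Its mean is $O(\tau)$ and its variance is $1+O(\tau)$. The orthogonality conditions give $\int\psi\,d\gamma'=O(\tau^2)$, whereas $\mathbb E\psi(Y_i)=\tau\|\psi\|_{L^2(\gamma)}^2$. Since $\psi$ is bounded, every Gaussian is at total variation distance at least $c_\psi\tau$ from $Y_i$.

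Thus, for all sufficiently small $\tau$,
$$
0<\delta\le C_\psi\,\lambda_i(1-\lambda_i)\inf_{m,K}d_{TV}^2\big(Y_i,\mathcal N(m,K)\big),
$$
and both sides tend to zero with $\tau$. Appending independent standard Gaussian coordinates gives the same example in every dimension. Hence the exponent in Theorem 1 cannot be lowered, and no weight can be increased by more than an absolute factor.
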